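\documentclass[10pt,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{tho}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Om{\Omega}
\def\pa{\partial}
\def\db{\bar\partial}
\def\vp{\varphi}
\def\nm#1{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{\bf Optimal regularity of solutions\\ to the plane $p$-Stokes system for $p$ close to two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract} - {\small We consider steady plane flows of a power-law fluid. Their velocity gradient is known to be H\"older continuous with an unspecified exponent. We find the best exponent for $|p-2|\le\delta$, where $\delta>0$ is an absolute constant, with no restriction on the size of the solution. If the force is Dini continuous, the velocity is locally of class $C^{1,1}$ for $p\le2$. For $p\ge2$ the stress and the pressure are locally Lipschitz continuous, and the velocity is of class $C^{1,\frac1{p-1}}$, like the Poiseuille flow. These facts follow from a linear decay estimate for mean oscillations. We also determine the first order behavior of the flow at every point where the strain rate vanishes.}

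\medskip
\noindent Keywords: power-law fluids, $p$-Stokes system, optimal regularity, Poiseuille flow.

\section{Introduction}

We are interested in the interior regularity of solutions to the system
\begin{equation}\label{PS}
\begin{aligned}
-\nabla\cdot S+\lambda\,u\cdot\nabla u+\nabla\pi&=f,\qquad S=|Du|^{p-2}Du,\\
\nabla\cdot u&=0,
\end{aligned}
\end{equation}
in an open set $\Om\subset\R^2$. Here $Du=\frac12(\nabla u+\nabla u^T)$ and $\lambda\in\{0,1\}$. For $\lambda=0$ this is the $p$-Stokes system. For $\lambda=1$ it governs the steady motion of a power-law fluid with inertia.

If $\lambda=0$ and $f=0$, two explicit solutions are
\begin{equation}\label{ex}
u=\big(|x_2|^{\frac p{p-1}},\,0\big)\qquad\text{and}\qquad u=\big(x_1x_2,\,-\tfrac12|x|^2\big).
\end{equation}
The first is the Poiseuille flow. Its stress is linear, and for $p>2$ its gradient has H\"older exponent exactly $\frac1{p-1}$. The second is a pure bending. Its strain rate $Du$ is linear, and for $p<2$ its stress has H\"older exponent exactly $p-1$. The problem of optimal regularity asks whether a solution can be worse than these. We prove that it cannot, provided that $|p-2|\le\delta$. The number $\delta$ is an absolute constant: it depends neither on the solution, nor on the force, nor on the function spaces in which the force is taken. We do not compute it, and we leave the problem open for $p$ far from $2$.

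The H\"older continuity of $\nabla u$ for plane flows with non-degenerate viscosity was proved by Kaplick\'y, M\'alek and Star\'a \cite{KMS}. For system \eqref{PS} the closest result is that of Diening, Kaplick\'y and Schwarzacher \cite{DKS}. They prove a decay estimate with an unspecified exponent, and deduce BMO and Campanato estimates for the stress. Related results are the boundary estimates in \cite{MS} and the potential estimates in \cite{MZZ}. To our knowledge, the optimal exponent was not known for any $p\ne2$.

Much more is known for the $p$-Laplace equation. In the plane the optimal exponent was found by Iwaniec and Manfredi \cite{IM}, and almost linear decay estimates are in \cite{BDW}. The $C^{1,\frac1{p-1}}$ regularity for a bounded right-hand side, the so-called $C^{p'}$ conjecture, was proved in \cite{ATU} in the plane, in \cite{LL} for $p$ close to $2$, and recently in \cite{Cp} in general. See also \cite{Sh} for $p$ close to $2$, and \cite{BDN} for systems. In that theory, $p$-harmonic functions are strictly better than $C^{1,\frac1{p-1}}$. Thanks to this gap, an expansion of the exponent to first order in $p-2$, as in \cite{LL}, is sufficient near $p=2$. For \eqref{PS} there is no gap, since the flows \eqref{ex} solve the homogeneous system. Thus an error of any order in $p-2$ in the exponent would destroy the result.

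Let us describe how we avoid such an error. In complex notation, \eqref{PS} is a perturbation of $\db^2X=0$, where $X$ stands for the strain rate if $p\le2$ and for the stress if $p\ge2$. We follow the linear part $L=az+b\bar z$ of $X$ along a sequence of shrinking discs. To first order in $p-2$, it moves according to an explicit system of ordinary differential equations in $\C^2$. The rest points of this system correspond to the flows \eqref{ex}, and we show that the distance from them, measured by $|a+b^2/\bar b|$, is contracted as the radius decreases. Since the rest points are exact solutions, the second order errors are proportional to the same distance, and the contraction absorbs them. The idea of following a polynomial projection by means of a logarithmic corrector comes from the work of Andersson, Shahgholian and Weiss \cite{ASW} on free boundary problems. The expansion of a power of a field with respect to the exponent is familiar from \cite{IS}.

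\begin{defi}\label{def}
Let $p>\frac32$ and $f\in L^{3/2}_{loc}(\Om)$. By a solution of \eqref{PS} we mean a field $u\in W^{1,p}_{loc}(\Om)$ such that \eqref{PS} holds in the sense of distributions for some distribution $\pi$.
\end{defi}

Given a point $x_0$, we denote by $(g)_r$ the mean value of $g$ on the disc $B_r(x_0)$, and we set
$$
\|g\|_{s,r}:=(|g|^s)_r^{1/s},\qquad \osc_r g:=\|g-(g)_r\|_{\frac32,r}.
$$
Further, we set
$$
U:=Du\quad\text{if } p\le 2,\qquad\qquad U:=S\quad\text{if } p\ge2 .
$$

\begin{tho}\label{T1}
There exist absolute constants $\delta\in(0,\frac1{32}]$ and $C$ with the following property. Let $|p-2|\le\delta$, and let $u$ be a solution of \eqref{PS} with $\lambda=0$. Then, for $B_R(x_0)\Subset\Om$ and $0<r\le R$,
\begin{equation}\label{main}
\frac{\osc_rU}{r}\le C\,\frac{\osc_RU}{R}+C\int_r^R\|Du\|_{\frac32,\rho}^{(2-p)_+}\,\osc_\rho f\,\frac{d\rho}{\rho}.
\end{equation}
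For $p\ge2$ the first factor in the integral is equal to $1$.
\end{tho}

\begin{coro}\label{C1}
Let $|p-2|\le\delta$, and let $u$ be a solution of \eqref{PS} with $\lambda=0$ and $f=0$. Then, for $B_R(x_0)\Subset\Om$,
$$
\|\nabla U\|_{L^\infty(B_{R/2}(x_0))}\le CR^{-1}\osc_RU.
$$
If $\Om=\R^2$ and $\liminf_{R\to\infty}R^{-1}\osc_RU=0$, then $u$ is affine.
\end{coro}

The next two theorems allow for the convective term.

\begin{tho}\label{T2}
Let $|p-2|\le\delta$, $\lambda\in\{0,1\}$, and let $u$ be a solution of \eqref{PS}. If $f\in L^s_{loc}(\Om)$ for some $s\in(2,\infty)$, then $U\in C^{0,1-\frac2s}_{loc}(\Om)$. If $f$ is locally Dini continuous, then $U\in C^{0,1}_{loc}(\Om)$, and
$$
\begin{array}{lll}
u\in C^{1,1}_{loc}(\Om),& S\in C^{0,p-1}_{loc}(\Om),&\text{for } p\le2,\\[1ex]
u\in C^{1,\frac1{p-1}}_{loc}(\Om),\quad& S,\ \pi\in C^{0,1}_{loc}(\Om),\quad&\text{for } p\ge2 .
\end{array}
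$$
\end{tho}

\begin{tho}\label{T3}
Let $0<|p-2|\le\delta$, $\lambda\in\{0,1\}$, and let $u$ be a solution of \eqref{PS} with $f$ locally Dini continuous. Assume that $Du(x_0)=0$. Then there are a number $k\in\R$, possibly zero, and Cartesian coordinates with origin at $x_0$ such that, as $x\to0$,
$$
Du=k\begin{pmatrix}x_2&0\\0&-x_2\end{pmatrix}+o(|x|)\ \text{ if } p<2,\qquad
S=k\begin{pmatrix}0&x_2\\x_2&0\end{pmatrix}+o(|x|)\ \text{ if } p>2.
$$
\end{tho}

Theorem \ref{T3} is false for $p=2$, when every solenoidal quadratic field solves the homogeneous Stokes system.

The flows \eqref{ex} show that the exponents $\frac1{p-1}$ and $p-1$ in Theorem \ref{T2}, and the growth condition in Corollary \ref{C1}, cannot be improved. For $p<2$ the $C^{1,1}$ estimate cannot be improved either. Indeed, define $g(t)>0$ by $(2t^2+2g^2)^{\frac{p-2}2}g=1$. This function is smooth, is not constant, and grows like $|t|^{2-p}$. For $0<\ell<1$ the fields
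$$
u^\ell=\Big(x_1x_2+2\ell\int_0^{x_2}g(t/\ell)\,dt,\ -\tfrac12|x|^2\Big)
$$
solve the homogeneous $p$-Stokes system, with $S_{12}$ constant and $\pi=S_{22}$. Their gradients are locally bounded, uniformly in $\ell$. However, the derivatives $\pa_2^2u^\ell_1=2g'(x_2/\ell)$ have no common modulus of continuity.

The paper is organized as follows. Sec.~2 contains three elementary lemmas. In Sec.~3 we write the system in complex form and introduce the reduced system for the linear part, whose explicit computation is postponed to the appendix. In Sec.~4 we compare a solution on two consecutive discs. In Sec.~5 we iterate this comparison and prove Theorem \ref{T1} and its corollary. Sec.~6 is devoted to Theorems \ref{T2} and \ref{T3}.

\section{Notations and some auxiliary results}

We identify $\R^2$ with $\C$, and write $z=x_1+ix_2=re^{i\vp}$, $\pa=\frac12(\pa_1-i\pa_2)$, $\db=\frac12(\pa_1+i\pa_2)$ and $\xi\cdot\eta=\re(\xi\bar\eta)$. To a vector field $v$ we associate $v^c:=v_1-iv_2$, so that
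\begin{equation}\label{dc}
2\db v^c=\nabla\cdot v-i\,{\rm curl}\,v .
\end{equation}
Hence, in a disc, $\im\db g=0$ holds if and only if $g=\pa\omega$ for a real distribution $\omega$.

We set $B=B_1(0)$ and $B'=B_{1/2}(0)$. By $\|\cdot\|_s$ we mean the norm of $L^s(B)$ with respect to the normalized measure, and $\|\cdot\|:=\|\cdot\|_{3/2}$. An affine map is a function $A=m+az+b\bar z$ with $m,a,b\in\C$. We call it linear if $m=0$, and we set
$$\nm A:=|m|+|a|+|b|.$$
By $P$ we denote the orthogonal projection of $L^2(B)$ onto the affine maps, and $Q:=I-P$. The operator $P$ extends continuously to $L^1(B)$, and the constant term of $PX$ is the mean value of $X$.

Throughout the paper
$$q:=2-\min\Big\{p,\frac p{p-1}\Big\},\qquad\text{so that}\quad 0\le q\le|p-2|\le\tfrac1{32}.$$
Except in Sec.~6, the letter $C$ denotes absolute constants. In particular, they do not depend on $q$. For $\xi,\eta\in\C$ we set
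$$
Y(\xi):=|\xi|^{-q}\xi,\quad N(\xi):=\xi-Y(\xi),\quad \Lambda(\xi):=\xi\log|\xi|,\quad \Gamma(\xi):=N(\xi)-q\Lambda(\xi),
$$
all these maps being zero at $\xi=0$, and
$$
w(\xi,\eta):=(|\xi|+|\eta|)^{\frac18}+(|\xi|+|\eta|)^{-\frac18}.
$$

\begin{lemma}\label{L1}
Let $\varrho=|\xi|+|\eta|>0$ and $w=w(\xi,\eta)$. Then
\begin{gather}
(Y(\xi)-Y(\eta))\cdot(\xi-\eta)\ge\tfrac12\varrho^{-q}|\xi-\eta|^2,\label{p1}\\
|Y(\xi)-Y(\eta)|+|\Lambda(\xi)-\Lambda(\eta)|\le Cw|\xi-\eta|,\label{p2}\\
|N(\xi)-N(\eta)|\le Cq\,w\min\{1,\varrho^{-\frac q2}\}|\xi-\eta|,\label{p3}\\
|\Gamma(\xi)-\Gamma(\eta)|\le Cq^2w|\xi-\eta|.\label{p4}
\end{gather}
Moreover, for every affine map $A\ne0$,
\begin{equation}\label{neg}
\int_B|A(z)|^{-\frac34}dx\le C\nm A^{-\frac34}.
\end{equation}
\end{lemma}

\begin{proof}
The Jacobian matrix of $\phi(|\xi|)\xi$ is symmetric, with eigenvalues $\phi(t)$ and $\phi(t)+t\phi'(t)$, where $t=|\xi|$. For $Y$ they are $t^{-q}$ and $(1-q)t^{-q}$, which gives \eqref{p1}. By Taylor's formula for $e^{-q\log t}$, the eigenvalues for $Y$, $\Lambda$, $N$, $\Gamma$ are bounded by $C(t^{1/16}+t^{-1/16})$ times $1$, $1$, $q$, $q^2$, respectively. On the segment from $\eta$ to $\xi$ we have
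$$\varrho\,|s-s_0|\le|s\xi+(1-s)\eta|\le\varrho,\qquad s_0=|\eta|/\varrho .$$
Integrating in $s$, we get Lipschitz bounds with the factor $\varrho^{1/16}+\varrho^{-1/16}$. This factor does not exceed $2w\min\{1,\varrho^{-q/2}\}$, and \eqref{p2}--\eqref{p4} follow.

Finally, one of $\re A$ and $\im A$ is a real affine function whose coefficients have size comparable to $\nm A$. For such a function, \eqref{neg} reduces to the local integrability of $|t|^{-3/4}$ on $\R$.
\end{proof}

We will use \eqref{neg} in the following form:
\begin{equation}\label{w6}
\|w(X,A)\|_6\le C\qquad\text{if}\quad \tfrac12\le\nm A\le C\ \text{ and }\ \|X\|\le C.
\end{equation}

We fix a function $\chi\in C_0^\infty(B)$ with $0\le\chi\le1$ and $\chi=1$ on $B'$. The next lemma is an estimate of div-curl type.

\begin{lemma}\label{L2}
Let $s\in[\frac32,2]$, $Z\in L^s(B)$ and $W\in L^{\frac s{s-1}}(B)$. If $\im\db^2Z=0$ and $\re\db^2W=0$ in $B$, then
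$$
\Big|\int_B\chi\,W\cdot Z\,dx\Big|\le C\|W\|_{6/5}\|Z\| .
$$
\end{lemma}

\begin{proof}
By \eqref{dc}, $\db Z=\pa\omega$ with $\omega$ real. Recall the negative norm theorem (see \cite{DRS}): for $1<t<\infty$, a distribution in $B$ whose gradient is in $W^{-1,t}(B)$ belongs to $L^t(B)$, and its norm modulo constants is controlled by that of the gradient. Hence $\omega\in L^s(B)$, and $\|\omega\|\le C\|Z\|$ after adding a constant.

The form $Z\,dz+\omega\,d\bar z$ is closed, so it is the differential of a function $g$. As $\db g=\omega$ is real, $g=\pa\psi$ with $\psi$ real. Thus $\psi\in W^{2,s}(B)$, $\pa^2\psi=Z$ and $\pa\db\psi=\omega$. Subtracting a real affine function and using the Sobolev--Poincar\'e inequality, we get $\|\psi\|_6+\|\nabla\psi\|_6\le C\|Z\|$.

The assumption on $W$ means that $\int_BW\cdot\pa^2\zeta\,dx=0$ for all real $\zeta\in W^{2,s}_0(B)$. The choice $\zeta=\chi\psi$ gives
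$$
\int_B\chi\,W\cdot Z\,dx=-\int_BW\cdot(2\,\pa\chi\,\pa\psi+\psi\,\pa^2\chi)\,dx,
$$
and H\"older's inequality ends the proof.
\end{proof}

For $\theta\in(0,\frac14]$ we set $(TZ)(z):=\theta^{-1}Z(\theta z)$. This operator leaves linear maps unchanged and multiplies constants by $\theta^{-1}$.

\begin{lemma}\label{L3}
There is an absolute constant $\theta\in(0,\frac14]$ with the following property. If $Z\in L^{3/2}(B)$, $E_1,E_2\in L^{3/2}(B')$ and
$$
\db^2Z=\re\db^2E_1+i\im\db^2E_2\quad\text{in }B',
$$
then
$$\|QTZ\|\le\tfrac14\|Z\|+C\big(\|E_1\|_{L^{3/2}(B')}+\|E_2\|_{L^{3/2}(B')}\big).$$
\end{lemma}

\begin{proof}
Extend $E_1$ and $E_2$ by zero. The Beurling transform $\mathcal S$ is bounded in $L^{3/2}(\C)$ and satisfies $\db\mathcal S=\pa$ (see \cite{AIM}). Therefore
$$Z_0:=\tfrac12\big(E_1+E_2+\mathcal S^2(\bar E_1-\bar E_2)\big)$$
solves the same equation as $Z$, and its norm is controlled by those of $E_1$ and $E_2$. The function $Z_1=Z-Z_0$ is biharmonic in $B'$, so $|\nabla^2Z_1|\le C\|Z_1\|$ in $B_{1/4}(0)$. By Taylor's formula, $\|QTZ_1\|\le C_0\theta\|Z_1\|$ with $C_0$ independent of $\theta$. Also, $\|QTZ_0\|\le C\theta^{-7/3}\|Z_0\|$. It is enough to take $C_0\theta\le\frac14$.
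\end{proof}

From now on $\theta$ is this number. Thus $\|TZ\|\le C\|Z\|$.

\section{The complex form and the reduced system}

The two cases $p\le2$ and $p\ge2$ lead to the same system,
\begin{equation}\label{CS}
\im\db^2(X-G)=0,\qquad \re\db^2(Y(X)-F)=0 .
\end{equation}
This expresses the classical duality between the stream function and the Airy stress function. To a symmetric trace-free matrix $M$ we associate $M^c:=M_{11}-iM_{12}$. Then $|M|=\sqrt2\,|M^c|$ and $2\db M^c=(\nabla\cdot M)^c$. We set
\begin{equation}\label{X}
X:=i\sqrt2\,(Du)^c\quad\text{if }p\le2,\qquad\qquad X:=\sqrt2\,S^c\quad\text{if }p>2 .
\end{equation}

\begin{lemma}\label{L4}
Let $u$ be a solution of \eqref{PS} with $\lambda=0$, and let $B_r(x_0)\Subset\Om$. Then $X\in L^{2-q}(B_r(x_0))$ solves \eqref{CS} in $B_r(x_0)$, for some $F,G\in L^6(B_r(x_0))$ such that
$$
\|G\|_{6,r}+\|X\|_{\frac32,r}^q\|F\|_{6,r}\le Cr\,\|Du\|_{\frac32,r}^{(2-p)_+}\osc_rf .
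$$
\end{lemma}

\begin{proof}
Since $\nabla\cdot u=0$, we have $(Du)^c=\pa u^c$. By \eqref{dc}, $\db^2(Du)^c=\frac14\Delta\db u^c$ is purely imaginary. The momentum equation reads $2\db S^c=2\pa\pi-f^c$. Let $\Phi$ be the convolution of $\frac1{\pi z}$ with the function equal to $-\frac12(f^c-(f^c)_r)$ in $B_r(x_0)$ and to zero outside. The Hardy--Littlewood--Sobolev inequality gives $\|\Phi\|_{6,r}\le Cr\osc_rf$. In $B_r(x_0)$ the distribution $\db^2(S^c-\Phi)=\frac14\Delta\pi$ is real.

If $p\le2$, then $Y(X)=i\sqrt2\,S^c$, and we take $G=0$, $F=i\sqrt2\,\Phi$. If $p>2$, then $Y(X)=\sqrt2\,(Du)^c$, and we take $G=\sqrt2\,\Phi$, $F=0$.
\end{proof}

System \eqref{CS} can also be written as
\begin{equation}\label{CS2}
\db^2X=\re\db^2(N(X)+F)+i\im\db^2G .
\end{equation}
For a linear map $L=az+b\bar z$ we set $\hat b:=b^2/\bar b$, with $\hat b=0$ if $b=0$, and
\begin{equation}\label{d}
L^*:=-\hat bz+b\bar z,\qquad d(L):=\nm{L-L^*}=|a+\hat b| .
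\end{equation}
The function $d$ is Lipschitz continuous and positively homogeneous of degree one. Writing $b=i|b|\bar\nu$ with $|\nu|=1$, we find
\begin{equation}\label{Ls}
L^*(z)=2i\,|b|\,\bar\nu^2\,(\nu\cdot z).
\end{equation}
For every real function $\phi$, the distribution $\db^2[i\bar\nu^2\phi(\nu\cdot z)]=\frac i4\phi''(\nu\cdot z)$ is purely imaginary. Therefore
\begin{equation}\label{exact}
\re\db^2N(L^*)=\re\db^2\Lambda(L^*)=\re\db^2\Gamma(L^*)=0 .
\end{equation}
In particular, $L^*$ solves \eqref{CS2} with $F=G=0$. For a general linear map $L$ we have $N(L)=q\Lambda(L)+O(q^2)$, and we look for an approximate solution $L+qH_L$.

\begin{prop}\label{P1}
To each linear map $L$ one can associate a linear map $\dot L$ and a function $H_L\in L^2(B)$ such that
\begin{equation}\label{H}
\db^2H_L=\re\db^2\Lambda(L)\ \text{ in }B,\qquad PH_L=0,\qquad TH_L=H_L+\dot L\log\theta ,
\end{equation}
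and the following properties hold.
\begin{itemize}
\item[i)] The map $L\mapsto(\dot L,H_L)$ is positively homogeneous of degree one and Lipschitz continuous, and $\nm{\dot L}+\|H_L\|_2\le Cd(L)$.
\item[ii)] There is an absolute constant $h_0>0$ such that
\begin{equation}\label{contr}
d(L-h\dot L)\le\Big(1-\frac h{16}\Big)\,d(L)\qquad\text{for }0\le h\le h_0 .
\end{equation}
\end{itemize}
\end{prop}

The vector field $L\mapsto\dot L$ is the reduced system mentioned in the introduction. Neither $\dot L$ nor $H_L$ depends on $q$. Proposition \ref{P1} is proved in the appendix.

\section{A crucial estimate: from one disc to the next}

In this section $X\in L^{2-q}(B)$ is a solution of \eqref{CS} in $B$, with $F,G\in L^6(B)$. We set
\begin{equation}\label{sig}
\sigma:=\|G\|_6+\|X\|^q\|F\|_6 .
\end{equation}
The map $N$ does not have a small Lipschitz constant near $0$ or near $\infty$. The next lemma shows that, on solutions, it behaves as if it did.

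\begin{lemma}\label{L5}
Assume that $\|X\|=1$ and $\sigma\le1$. Let $A$ be an affine map with $\nm A\le\nm{PX}$, and let $E\in L^6(B)$ satisfy $\re\db^2(N(A)-E)=0$. Then
$$
\|N(X)-N(A)\|_{L^{3/2}(B')}\le Cq\big(\|X-A\|+\|E\|_6+\sigma\big).
$$
\end{lemma}

\begin{proof}
Note that $\nm A\le C$. Suppose first that $\nm A\ge\frac12$. Set $V=Y(X)-Y(A)$. By \eqref{p2}, \eqref{w6} and H\"older's inequality, $\|V\|_{6/5}\le C\|X-A\|$. Since $Y(A)=A-N(A)$, the functions
$$Z=X-A-G,\qquad W=V-F-E$$
satisfy the assumptions of Lemma \ref{L2} with $s=2-q$. Moreover,
$$V\cdot(X-A)=W\cdot Z+(F+E)\cdot Z+V\cdot G.$$
Multiplying by $\chi$, integrating and using \eqref{p1}, we obtain
\begin{equation}\label{cac}
\int_{B'}(|X|+|A|)^{-q}|X-A|^2dx\le C\big(\|X-A\|+\|E\|_6+\sigma\big)^2 .
\end{equation}
The claim follows from \eqref{p3}, \eqref{w6}, \eqref{cac} and H\"older's inequality, because $\frac16+\frac12=\frac23$.

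Now suppose that $\nm A<\frac12$. Then $\|X-A\|\ge\frac12$, so it suffices to bound the left-hand side by $Cq$. We repeat the argument leading to \eqref{cac} with $A$ and $E$ replaced by zero. As $\|Y(X)\|_{6/5}\le1$, we get $\int_{B'}|X|^{2-q}dx\le C$. By \eqref{p3}, $|N(\xi)|\le Cq(1+|\xi|^{9/8})$. Since $\frac98\cdot\frac32<2-q$, the bound follows.
\end{proof}

We write $PX=m+L$, with $m$ constant and $L$ linear, and we set
\begin{equation}\label{quant}
\kappa:=|m|,\qquad d:=d(L),\qquad e:=\|QX-qH_L\|,\qquad \tilde e:=\|QX\| .
\end{equation}
The same quantities for $X':=TX$ are marked by a prime. Finally, let $h:=q|\log\theta|$, so that $q\le h\le Cq$.

\begin{prop}\label{P2}
If $q$ is smaller than an absolute constant, then
\begin{gather}
|m'-\theta^{-1}m|+\nm{L'-L+h\dot L}\le Ce,\label{s1}\\
e'\le\tfrac12e+C(q\kappa+q^2d+\sigma).\label{s2}
\end{gather}
If in addition $\kappa>0$ and $\kappa\ge2\nm L$, then
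\begin{gather}
|m'-\theta^{-1}m|+\nm{L'-L}\le C\tilde e,\label{s3}\\
\tilde e'\le\tfrac12\tilde e+C\big(\kappa^{-1}\nm L^2+\sigma\big).\label{s4}
\end{gather}
\end{prop}

\begin{proof}
Set $Z=QX-qH_L$. By \eqref{H},
\begin{equation}\label{dec}
X'=\theta^{-1}m+L-h\dot L+qH_L+TZ .
\end{equation}
Applying $P$, we get \eqref{s1}. In the same way, $X'=\theta^{-1}m+L+TQX$ gives \eqref{s3}.

If $\sigma\ge\|X\|$, then \eqref{s2} and \eqref{s4} are trivial, because $e'+\tilde e'\le C\|X\|$. For $t>0$, the substitution $(X,G,F)\mapsto(tX,tG,t^{1-q}F)$ preserves \eqref{CS} and multiplies $L$, $\sigma$ and all the quantities \eqref{quant} by $t$. So we may assume that $\|X\|=1$ and $\sigma\le1$.

Let us prove \eqref{s2}. Set $\mu=\kappa+e+qd$. By Proposition \ref{P1}, $\|X-L\|\le C\mu$. We claim that
\begin{equation}\label{res}
\|N(L)-N(L^*)\|_6\le C\mu,\qquad \|\Gamma(L)-\Gamma(L^*)\|_6\le Cq\mu .
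\end{equation}
If $\nm L\ge\frac12$, then \eqref{p3}, \eqref{p4} and \eqref{w6} bound the two norms by $Cqd$ and $Cq^2d$. If $\nm L<\frac12$, they are bounded by $Cq$ and $Cq^2$, while $\frac12\le\|X-L\|\le C\mu$. This proves \eqref{res}.

By \eqref{exact}, Lemma \ref{L5} applies with $A=L$ and $E=N(L)-N(L^*)$. Hence
$$\|N(X)-N(L)\|_{L^{3/2}(B')}\le Cq(\mu+\sigma).$$
From \eqref{CS2}, \eqref{exact} and \eqref{H} we get
$$
\db^2Z=\re\db^2\big(N(X)-N(L)+\Gamma(L)-\Gamma(L^*)+F\big)+i\im\db^2G .
$$
Thus Lemma \ref{L3} yields $\|QTZ\|\le\frac14e+C(q\mu+\sigma)$. On the other hand, by \eqref{dec},
$$QX'-qH_{L'}=QTZ+q(H_L-H_{L'}),$$
and $\|H_L-H_{L'}\|\le C\nm{L-L'}\le C(e+qd)$ by Proposition \ref{P1} and \eqref{s1}. Therefore $e'\le\frac14e+C(q\mu+\sigma)$, which gives \eqref{s2} for small $q$.

Let us prove \eqref{s4}. Take $A=m+L$ and
$$E=N(A)-N(m)-\nabla N(m)L,$$
where $\nabla N$ is the real Jacobian matrix. Then $N(A)-E$ is affine. Since $|\nabla^2N(\xi)|\le Cq|\xi|^{-1-q}$ and $|L(z)|\le\kappa/2$ in $B$, we have $|E|\le Cq\kappa^{-1-q}\nm L^2$. If $\kappa\ge\frac14$, this is at most $C\kappa^{-1}\nm L^2$. If $\kappa<\frac14$, then $|E|\le Cq$ and $\tilde e\ge1-\nm A\ge\frac58$. In both cases
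$$|E|\le C\big(\kappa^{-1}\nm L^2+q\tilde e\big).$$
The function $QX=X-A$ satisfies
$$
\db^2QX=\re\db^2\big(N(X)-N(A)+E+F\big)+i\im\db^2G,
$$
and $QX'=QTQX$. Lemmas \ref{L3} and \ref{L5} give
$$\tilde e'\le\tfrac14\tilde e+C\big(q\tilde e+\kappa^{-1}\nm L^2+\sigma\big),$$
and \eqref{s4} follows for small $q$.
\end{proof}

\begin{rem}
The important feature of \eqref{s2} is that the error is $q^2d(L)$ rather than $q^2\nm L$. The latter would only give the H\"older exponent $1-Cq^2$ for $U$.
\end{rem}

\section{Proof of Theorem \ref{T1} and Corollary \ref{C1}}

{\bf Proof of Theorem \ref{T1}} - The estimate is obvious for $r\ge R/2$. Let $r<R/2$, set $r_j=\theta^jR/2$, and choose $J$ with $r_{J+1}<r\le r_J$. With $X$ as in \eqref{X}, set
$$X_j(z):=r_j^{-1}X(x_0+r_jz),\qquad\text{so that}\quad X_{j+1}=TX_j .$$
By Lemma \ref{L4}, $X_j$ solves a system of the form \eqref{CS} in $B$, whose data are $r_j^{-1}G(x_0+r_jz)$ and $r_j^{q-1}F(x_0+r_jz)$. The corresponding number \eqref{sig} satisfies
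\begin{equation}\label{sj}
\sigma_j\le C\|Du\|_{\frac32,r_j}^{(2-p)_+}\osc_{r_j}f\le C\int_{r_j}^{2r_j}\|Du\|_{\frac32,\rho}^{(2-p)_+}\osc_\rho f\,\frac{d\rho}\rho .
\end{equation}
We attach the index $j$ to the quantities of Sec.~4 computed for $X_j$, and we set
$$o_j:=\|X_j-m_j\|=r_j^{-1}\osc_{r_j}U .$$
Directly from the definitions,
\begin{equation}\label{equiv}
\nm{L_j}+e_j+\tilde e_j\le Co_j,\qquad o_j\le C\big(\nm{L_j}+\min\{e_j,\tilde e_j\}\big),\qquad o_{j+1}\le Co_j .
\end{equation}
Let $M$ be any number larger than $o_0+\sum_{j<J}\sigma_j$. In view of \eqref{sj}, it is enough to prove that
\begin{equation}\label{goal}
o_J\le CM .
\end{equation}

\emph{Step 1: an estimate valid on every disc.} We take $q$ so small that Proposition \ref{P2} holds and $h\le h_0$. From \eqref{s1}, \eqref{s2} and Proposition \ref{P1} we get
\begin{align*}
\kappa_{j+1}&\ge4\kappa_j-Ce_j,&
d_{j+1}&\le\big(1-\tfrac q{16}\big)d_j+Ce_j,\\
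e_{j+1}&\le\tfrac12e_j+C(q\kappa_j+q^2d_j+\sigma_j),&
\nm{L_{j+1}-L_j}&\le C(qd_j+e_j).
\end{align*}
Let $k\le J$. Summing the first three inequalities over $j<k$, we find
\begin{gather}
3\sum_{j<k}\kappa_j\le\kappa_k+C\sum_{j<k}e_j,\qquad\quad
q\sum_{j<k}d_j\le CM+C\sum_{j<k}e_j,\label{sum1}\\
\sum_{j\le k}e_j\le CM+Cq\sum_{j<k}\kappa_j+Cq^2\sum_{j<k}d_j .\label{sum2}
\end{gather}
We insert \eqref{sum1} in \eqref{sum2}. For small $q$, the term $Cq\sum_{j<k}e_j$ is absorbed by the left-hand side. Using \eqref{sum1} again and the fourth inequality, we arrive at
\begin{equation}\label{sum3}
\sum_{j\le k}e_j+q\sum_{j<k}d_j+\sum_{j<k}\nm{L_{j+1}-L_j}\le C(M+q\kappa_k).
\end{equation}
In particular, by \eqref{equiv},
\begin{equation}\label{ph1}
o_k\le C(M+q\kappa_k),\qquad 0\le k\le J .
\end{equation}

\emph{Step 2: the discs on which the mean value dominates.} Let $K$ be a large absolute constant, to be chosen below, and assume that $qK\le1$. If $\kappa_j\le KM$ for all $j\le J$, then \eqref{ph1} gives \eqref{goal}. Otherwise, let $k\le J$ be the first index with $\kappa_k>KM$. We have
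$$\nm{L_k}+\tilde e_k\le C_1M,$$
with $C_1$ independent of $K$. This is clear if $k=0$. If $k\ge1$, it follows from \eqref{ph1} at the index $k-1$ and from \eqref{equiv}. We show by induction that
\begin{equation}\label{ind}
\nm{L_j}+\tilde e_j\le C_2M,\qquad \kappa_j\ge2^{j-k}KM,\qquad k\le j\le J,
\end{equation}
for a constant $C_2\ge C_1$ independent of $K$.

Suppose that \eqref{ind} holds for $k\le j<l$, where $k<l\le J$. If $K\ge2C_2$, then \eqref{s3} and \eqref{s4} apply to these indices. If also $K\ge C_2^2$, then
$$\sum_{j=k}^{l-1}\kappa_j^{-1}\nm{L_j}^2\le 2C_2^2M/K\le2M .$$
Summing \eqref{s4}, and then \eqref{s3}, we obtain
$$
\nm{L_l}+\sum_{j=k}^l\tilde e_j\le C_3M,
$$
where $C_3$ depends neither on $C_2$ nor on $K$. We choose $C_2=\max\{C_1,C_3\}$. Further, \eqref{s3} gives
$$\kappa_l\ge4\kappa_{l-1}-CC_2M\ge2\kappa_{l-1},$$
provided that $K\ge CC_2$. We now fix $K$ satisfying these three conditions, and then $\delta\le1/K$ so small that all the previous restrictions on $q$ hold. This proves \eqref{ind}. By \eqref{equiv}, estimate \eqref{goal} follows. \qed

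\medskip
\noindent{\bf Proof of Corollary \ref{C1}} - We apply \eqref{main} on the discs of radius $R/2$ centered at the points of $B_{R/2}(x_0)$. Around each of these points, $\osc_rU$ is bounded by $Cr/R$ times the mean oscillation on $B_R(x_0)$. Campanato's characterization of Lipschitz functions (see \cite{G}) gives the first assertion. Letting $R\to\infty$ along a suitable sequence, we find that $U$ is constant. Then $Du$ is constant and $u$ is affine. \qed

\section{Proof of Theorem \ref{T2} and Theorem \ref{T3}}

In this section the constants may depend on $u$, $f$ and the exponents. All estimates are meant for small $r$, uniformly for $x_0$ in a compact subset of $\Om$. We use the characterizations of H\"older spaces by Morrey and Campanato \cite{G}, and Korn's inequality in the form (see \cite{DRS})
\begin{equation}\label{korn}
\osc_r\nabla u\le C\osc_rDu .
\end{equation}
We also recall that, for $\beta>0$, the bound $\osc_rg\le Cr^{-\beta}$ implies $\|g\|_{3/2,r}\le Cr^{-\beta}$, by summation over dyadic radii.

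\medskip
\noindent{\bf Proof of Theorem \ref{T2}} - Let first $\lambda=0$. For $\gamma>0$ and $\beta\ge0$, Theorem \ref{T1} gives the implication
\begin{equation}\label{boot}
\osc_rf\le Cr^{-\gamma},\quad\|U\|_{\frac32,r}\le Cr^{-\beta}\quad\Longrightarrow\quad\osc_rU\le Cr^{1-\gamma-q\beta}.
\end{equation}
The second assumption always holds with $\beta=\frac43$. Suppose that the first one holds with $\gamma<1$. If $\gamma+q\beta\ge1$, then $q\beta>0$, and \eqref{boot} allows us to replace $\beta$ by $q\beta$. After finitely many steps we have $\gamma+q\beta<1$. Then $U$ is H\"older continuous, hence locally bounded, and we may take $\beta=0$. Thus $U\in C^{0,1-\gamma}_{loc}(\Om)$. For $f\in L^s_{loc}(\Om)$ we take $\gamma=\frac2s$.

If $f$ is locally Dini continuous, then $U$ is locally bounded by what we have just proved. So the integral in \eqref{main} is bounded, and $U$ is locally Lipschitz continuous. The remaining assertions follow from \eqref{korn}, from the $(1-q)$-H\"older continuity of the map $Y$ and, as regards the pressure, from the equation.

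Now let $\lambda=1$. Since $|p-2|\le\frac1{32}$, Sobolev's embedding gives $u\cdot\nabla u\in L^{9/5}_{loc}(\Om)$. So $u$ solves \eqref{PS} with $\lambda=0$ and with the force $\tilde f=f-u\cdot\nabla u$. We apply \eqref{boot} with $\gamma=\frac{10}9$ and $\beta=\frac43$, and we get $\|U\|_{3/2,r}\le Cr^{-1/4}$. As $|Du|\le1+|U|$, inequality \eqref{korn} yields $\|\nabla u\|_{3/2,r}\le Cr^{-1/4}$. By Morrey's theorem $u$ is locally bounded, so
$$\|u\cdot\nabla u\|_{\frac32,r}\le Cr^{-\frac14}.$$
Hence $\osc_r\tilde f\le Cr^{-\gamma}$ for some $\gamma<1$. By the first part of the proof and \eqref{korn}, $\nabla u$ is locally H\"older continuous. The same is then true of $u\cdot\nabla u$. Thus $\tilde f$ satisfies the same assumption as $f$, and the case $\lambda=0$ applies. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{T3}} - By Theorem \ref{T2} we may include the convective term in the force. We use the notation of Sec.~5. Now $\sum_j\sigma_j<\infty$, so $M$ can be chosen independent of $J$. Since $X$ is Lipschitz continuous and $X(x_0)=0$, the sequence $\kappa_j$ is bounded. As $q>0$, estimates \eqref{sum1} and \eqref{sum3} show that
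$$\sum_j\big(\kappa_j+e_j+d_j+\nm{L_{j+1}-L_j}\big)<\infty .$$
Therefore $L_j$ converges to a linear map $L$ with $d(L)=0$, and $H_{L_j}\to0$. It follows that $X_j\to L$ in $L^{3/2}(B)$. The convergence is uniform, because the $X_j$ have a common Lipschitz constant. Since $r_{j+1}/r_j=\theta$ is fixed, this means that $X(x_0+z)=L(z)+o(|z|)$.

Finally, $L=L^*$ has the form \eqref{Ls}. With $\nu^\perp=i\nu$, one has
$$(\nu\otimes\nu-\nu^\perp\otimes\nu^\perp)^c=\bar\nu^2,\qquad(\nu\otimes\nu^\perp+\nu^\perp\otimes\nu)^c=-i\bar\nu^2.$$
Taking the $x_2$-axis in the direction of $\nu$ and recalling \eqref{X}, we obtain the stated expansions. \qed

\appendix
\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

{\bf Proof of Proposition \ref{P1}} - \emph{Construction.} Let $L=az+b\bar z$. Since $\Lambda(L)$ is odd, we can write
$$
\Lambda(L)=L\log r+r\sum_{j\ \rm odd}g_je^{ij\vp},
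$$
where the $g_j$ are the Fourier coefficients of $\Lambda(L(e^{i\vp}))$. We evaluate the identity
$$\db^2(r^se^{ij\vp})=\tfrac14(s-j)(s-j-2)\,r^{s-2}e^{i(j+2)\vp},$$
and its derivative with respect to $s$, at $s=1$. This gives
$$
\db^2(re^{ij\vp})=\frac{j^2-1}{4r}e^{i(j+2)\vp},\qquad
\db^2(z\log r)=-\frac{e^{3i\vp}}{2r},\qquad
\db^2(\bar z\log r)=\frac{e^{i\vp}}{2r}.
$$
These formulas hold in the sense of distributions, because the functions belong to $W^{2,1}_{loc}(\C)$. Hence $\db^2\Lambda(L)=r^{-1}\sum_nt_ne^{in\vp}$, with
$$
t_3=-\frac a2,\qquad t_1=\frac b2,\qquad t_{j+2}=\frac{j^2-1}4\,g_j\quad(j\ne\pm1).
$$
The real part of this distribution has the coefficients $s_n=\frac12(t_n+\bar t_{-n})$. We define $\dot L=\dot az+\dot b\bar z$ by
\begin{equation}\label{dot}
\dot a:=-2s_3=\frac a2-6\bar g_{-5},\qquad \dot b:=2s_1=\frac b2+2\bar g_{-3},
\end{equation}
and we set
$$
\widetilde H_L:=\dot L\log r+r\sum_{j\ {\rm odd},\ j\ne\pm1}\frac{4s_{j+2}}{j^2-1}\,e^{ij\vp},\qquad H_L:=Q\widetilde H_L .
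$$
The quotient $((j+4)^2-1)/(j^2-1)$ is bounded for $j\ne\pm1$. So $(\dot L,\widetilde H_L)$, with $\widetilde H_L$ measured in $L^2(B)$, is a bounded real-linear function of $a$, $b$ and $(g_j)_{j\ne\pm1}\in\ell^2$.

By construction, $\db^2\widetilde H_L=\re\db^2\Lambda(L)$ and $T\widetilde H_L=\widetilde H_L+\dot L\log\theta$. Since $\widetilde H_L$ is odd, $P\widetilde H_L$ is linear, and so it is left unchanged by $T$. This proves \eqref{H}.

\smallskip
\emph{Proof of i).} For $t>0$ we have $\Lambda(tL)=t\Lambda(L)+(t\log t)L$. Hence the coefficients $g_j$ with $j\ne\pm1$ are positively homogeneous of degree one in $L$. On the set $\frac12\le\nm L\le2$, the sequence $(g_j)\in\ell^2$ is a Lipschitz function of $L$. This follows from \eqref{p2}, from \eqref{neg} written in polar coordinates, and from Parseval's identity. By homogeneity, $L\mapsto(\dot L,H_L)$ is globally Lipschitz continuous. By \eqref{exact}, all the $s_n$ vanish for $L^*$. Comparing $L$ with $L^*$, we get $\nm{\dot L}+\|H_L\|_2\le Cd(L)$.

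\smallskip
\emph{Explicit form of $\dot L$.} By continuity, it is enough to prove ii) when $ab\ne0$ and $|a|\ne|b|$. Set
$$t=a/b,\qquad\tau=|t|,\qquad\zeta=a/\hat b=t\,\bar b/b .$$
For $k\ge1$, let $l_k$ be the coefficient of $e^{-2ik\vp}$ in $\log|L(e^{i\vp})|$. The series of the logarithm gives
$$
l_k=\frac{(-1)^{k+1}}{2k}\,\bar t^{\,k}\quad\text{if }\tau<1,\qquad\qquad
l_k=\frac{(-1)^{k+1}}{2k}\,t^{-k}\quad\text{if }\tau>1 .
$$
We have $g_{-3}=bl_1+al_2$ and $g_{-5}=bl_2+al_3$. Therefore
$$
\begin{array}{lll}
g_{-3}=\frac14\,b\,\bar t\,(2-\tau^2),\quad& g_{-5}=-\frac1{12}\,b\,\bar t^{\,2}(3-2\tau^2),\quad&\text{if }\tau<1,\\[1ex]
g_{-3}=\frac14\,b\,t^{-1},& g_{-5}=-\frac1{12}\,b\,t^{-2},&\text{if }\tau>1 .
\end{array}
$$
Substituting in \eqref{dot}, we find
\begin{equation}\label{ode}
\dot a=\frac a2(1+\alpha\zeta),\quad\dot b=\frac b2(1+\beta\zeta),\quad
(\alpha,\beta)=\begin{cases}(3-2\tau^2,\ 2-\tau^2)&\text{if }\tau<1,\\(\tau^{-4},\ \tau^{-2})&\text{if }\tau>1.\end{cases}
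\end{equation}

\smallskip
\emph{Proof of ii).} Let $v=a+\hat b=\hat b(1+\zeta)$, so that $d(L)=|v|$. Denote by $\dot v$ the derivative of $v$ in the direction $\dot L$. By \eqref{ode},
$$
2\dot v=\hat b\,\big[1+\zeta+\alpha\zeta^2+\beta(2\zeta-\bar\zeta)\big].
$$
Set $x=\re\zeta\in[-\tau,\tau]$. Since $\re\zeta^2=2x^2-\tau^2$, we get
$$
2\,v\cdot\dot v=|b|^2\big(|1+\zeta|^2+\Psi\big),\qquad
\Psi:=2(\alpha-\beta)x^2+(\alpha\tau^2+\beta)x+(3\beta-\alpha)\tau^2 .
$$
We claim that
\begin{equation}\label{alg}
\Psi+\tfrac34|1+\zeta|^2\ge0 .
\end{equation}
If $\tau>1$, then $\Psi$ is a concave function of $x$, and its values at $x=\pm\tau$ are $(1\pm\tau^{-1})^2$. So $\Psi\ge0$.

If $\tau<1$, the left-hand side of \eqref{alg} is
$$
2(1-\tau^2)x^2+(2+2\tau^2-2\tau^4)x+(3-\tau^2)\tau^2+\tfrac34(1+2x+\tau^2).
$$
On $[-\tau,\tau]$ its derivative with respect to $x$ is at least $\frac72-4\tau(1-\tau^2)>0$. Its value at $x=-\tau$ is
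$$(1-\tau)^2\big(2\tau^3+\tau^2-2\tau+\tfrac34\big).$$
By convexity $2\tau^3\ge\frac32\tau-\frac12$, so the last factor is at least $\tau^2-\frac12\tau+\frac14>0$. This proves \eqref{alg}, which means that
\begin{equation}\label{rate}
v\cdot\dot v\ge\tfrac18|v|^2 .
\end{equation}

It remains to pass to a finite step. By \eqref{ode} and i), we have $|\dot b|\le C\min\{|b|,|v|\}$ and $|\dot v|\le C|v|$. The second derivatives of $b\mapsto\hat b$ are bounded by $C/|b|$. Hence, for small $h$, Taylor's formula and \eqref{rate} give
$$
d(L-h\dot L)\le|v-h\dot v|+Ch^2\frac{|\dot b|^2}{|b|}
\le\Big[\Big(1-\frac h4+Ch^2\Big)^{\frac12}+Ch^2\Big]\,|v| .
$$
This implies \eqref{contr} if $h_0$ is small enough. \qed

\end{document}
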